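\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{conjecture*}{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\Or}{\mathrm{or}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\begin{document}

\title[A dilogarithmic kernel in bounded cohomology]{A dilogarithmic kernel in bounded cohomology\\ and a theorem of Ott}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Ott's theorem that strongly reducible classes in the continuous bounded cohomology of $\PSL(2,\R)$ vanish. The bounded primitive is a single integral over the real line against the derivative of Rogers' dilogarithm. By an independent and longer argument, we then show that all classes of degree greater than two vanish, as conjectured by Monod.
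\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the results}

Gromov's work \cite{Gromov} made bounded cohomology a basic invariant of discrete groups, and Burger and Monod \cite{BM99,BM02,Monod} developed its continuous counterpart for locally compact groups. Computations remain scarce even for Lie groups and trivial real coefficients, where the expected answer is the following.

\begin{conjecture*}[Monod \cite{MonodICM}]
For a connected semisimple Lie group $G$ with finite center, the comparison map $H^n_{\cb}(G;\R)\to H^n_{\mathrm c}(G;\R)$ is bijective for every $n$.
\end{conjecture*}

For $\PSL_2(\R)$ this is known in degrees $n\le2$, and what remains is the assertion that $H^n_{\cb}(G;\R)=0$ for $n>2$. The case $n=3$ is due to Burger and Monod \cite{BMSL2} and the case $n=4$ to Hartnick and Ott \cite{HO}; see also \cite{BS}. In arbitrary degree, Ott studied the \emph{strongly reducible} classes, which are the cup products $\alpha'\smallsmile\alpha''$ with $\alpha'\in H^2_{\cb}(G;\R)$ and $\alpha''\in H^{n-2}_{\cb}(G;\R)$. Our first aim is a short proof of his main result.

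\begin{theorem}[Ott \cite{Ott}]\label{thm:Ott}
If $G$ is a connected Lie group locally isomorphic to $\PSL_2(\R)$ and $n>2$, then every strongly reducible class in $H^n_{\cb}(G;\R)$ is zero.
\end{theorem}

The proof consists of one formula on the boundary $B=\R\cup\{\infty\}$. For $t\in\R$ and $x,y\in B\setminus\{t\}$ put
\begin{equation}\label{eq:kernel}
u_t(x,y)=\frac1{t-x}-\frac1{t-y},\qquad e_t=u_t\log|u_t|,\qquad k_t=\delta e_t,
\end{equation}
with the conventions $1/\infty=0$ and $0\log0=0$. Here $\delta$ is the homogeneous coboundary, so that $k_t(x,y,z)=e_t(y,z)-e_t(x,z)+e_t(x,y)$. We write $\Or$ for the orientation cocycle (see Section \ref{subsec:boundary}).

\begin{theorem}\label{thm:formula}
Let $G=\PSL_2(\R)$, let $n>2$, and let $c\in L^\infty(B^{n-1})^G$ be a cocycle. Then
\begin{equation}\label{eq:primitive}
p(x_0,\dots,x_{n-1})=\frac1{\pi^2}\int_\R k_t(x_0,x_1,x_2)\,c(t,x_2,\dots,x_{n-1})\,dt
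\end{equation}
defines an element of $L^\infty(B^n)^G$ with $\delta p=\Or\cup c$ and $\|p\|_\infty\le\|c\|_\infty$.
\end{theorem}

Ott obtains his primitive by solving two successive partial differential equations and controlling the growth of the solutions. The simplest earlier route that we know is the recent one of Bucher and Frigerio \cite{BF}, which extends work of Marasco \cite{Marasco}. They cut the area cocycle of a hyperbolic surface into pieces along the translates of a fundamental domain, multiply each piece with a cone of the other factor, and sum over the fundamental group. For the Lie group they record only the vanishing of the square of the Euler class. However, \cite[Cor.~2]{BF} yields Theorem \ref{thm:Ott} once one knows that the area class spans $H^2_{\cb}$ and that restriction to a uniform lattice is injective.

Formula \eqref{eq:primitive} uses the same principle as \cite{BF}, namely pairing a summable family of cocycles with a family of cones. The simplification lies in the family. Our $k_t$ is a cocycle by its very definition, and it is equivariant under all of $G$. Thus the lattice, the transfer, the fundamental domain, the straightening of simplices and Stokes' theorem all drop out, and no hyperbolic geometry remains. Besides passing to the quotient by the center, we need only the boundary model, in which $H^2_{\cb}$ can be read off directly.

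The kernel has classical origins. Up to a constant factor, $k_t(0,1,\infty)$ is the derivative of Rogers' dilogarithm, whose relation with $\Or\cup\Or$ appears in \cite{BMSL2}. The homogeneity that makes $k_t$ equivariant is that of the entropy cocycle of Cathelineau \cite{Cathelineau} and Kontsevich \cite{Kontsevich}. We were led to $k_t$ by sweeping the area of an ideal triangle to the boundary with the Poisson kernel, but this plays no role in the proof.

\medskip

Our second aim is to remove the reducibility hypothesis. This requires a different and longer argument, on which the proof of Theorem \ref{thm:Ott} does not depend.

\begin{theorem}\label{thm:all}
If $G$ is a connected Lie group locally isomorphic to $\PSL_2(\R)$, then $H^n_{\cb}(G;\R)=0$ for all $n>2$.
\end{theorem}

To our knowledge this is new for $n\ge5$. The proof carries over to the hyperbolic plane the aligned chains with which Bucher and Monod \cite{BuMo} treated groups acting on trees. In a tree, two lines through a long segment agree along it. In the plane, two lines near a long segment are only exponentially close along it. We absorb the resulting error into a coboundary, in the spirit of Sinai's lemma on H\"older functions of a shift \cite[Lemma~1.6]{Bowen}.

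\medskip

Section \ref{sec:cohomology} states the general facts that we use. Section \ref{sec:primitives} contains the complete proofs of Theorems \ref{thm:Ott} and \ref{thm:formula}. Section \ref{sec:aligned} proves Theorem \ref{thm:all}.

\section{Cohomology}\label{sec:cohomology}

\subsection{Continuous bounded cohomology}\label{subsec:cb}

An $n$-cochain on a set is a real function of $n+1$ points. For cochains $f$ and $f'$ of degrees $n$ and $m$, put
\begin{align*}
(\delta f)(x_0,\dots,x_{n+1})&=\sum_{j=0}^{n+1}(-1)^jf(x_0,\dots,\widehat{x_j},\dots,x_{n+1}),\\
(f\cup f')(x_0,\dots,x_{n+m})&=f(x_0,\dots,x_n)\,f'(x_n,\dots,x_{n+m}).
\end{align*}
These operations obey the Leibniz rule $\delta(f\cup f')=\delta f\cup f'+(-1)^nf\cup\delta f'$. The ring $H^\bullet_{\cb}(G;\R)$ is the cohomology of the bounded continuous cochains on $G$ that are invariant under left translation.

If $G$ is connected and locally isomorphic to $\PSL_2(\R)$, then its quotient by its center is $\PSL_2(\R)$. Pull-back along a quotient map with amenable kernel is an isomorphism on $H^\bullet_{\cb}$ \cite[Cor.~7.5.10]{Monod}, and it preserves cup products. We may therefore assume from now on that $G=\PSL_2(\R)$.

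\subsection{The boundary model}\label{subsec:boundary}

The group $G$ acts on $B$ by fractional linear maps, preserving the Lebesgue measure class. This action is amenable, so \cite[Thm.~7.5.3]{Monod} provides a canonical isomorphism
\begin{equation}\label{eq:model}
H^\bullet_{\cb}(G;\R)\cong H^\bullet\bigl(L^\infty(B^{\bullet+1})^G,\delta\bigr).
\end{equation}
It respects cup products. Indeed, both complexes pull back multiplicatively to the corresponding complex on the amenable $G$-space $G\times B$, and these pull-backs induce the canonical isomorphisms.

There are two $G$-orbits of triples of distinct points of $B$, and they are exchanged by odd permutations. The \emph{orientation cocycle} $\Or$ equals $1$ on the orbit of $(0,1,\infty)$ and $-1$ on the other. Hence $L^\infty(B^3)^G$ is spanned by $\Or$ and the constant $1=\delta1$, so that $H^2_{\cb}(G;\R)$ is spanned by $[\Or]$.

\section{Construction of primitives}\label{sec:primitives}

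\subsection{The kernel}

\begin{lemma}\label{lem:kernel}
Let $\x$ be a triple of distinct points of $B$.
\begin{enumerate}
\item[(i)] For $g\in G$ we have $k_{gt}(g\x)\,g'(t)=k_t(\x)$ for all but finitely many $t$.
\item[(ii)] We have $\int_\R|k_t(\x)|\,dt=\pi^2$ and $\int_\R k_t(\x)\,dt=\pi^2\,\Or(\x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Represent $g$ by a matrix of determinant one, and let $j(x)$ be the denominator of $gx$. Then $gx-gy=(x-y)/(j(x)j(y))$ and $g'(t)=j(t)^{-2}$. Since $u_t(x,y)=(x-y)/((t-x)(t-y))$, we get $u_{gt}(gx,gy)\,g'(t)=u_t(x,y)$. By continuity this persists when one of $x,y,gx,gy$ is $\infty$. Therefore
\[
e_{gt}(gx,gy)\,g'(t)=e_t(x,y)-u_t(x,y)\log g'(t).
\]
Now apply $\delta$ and note that $\delta u_t=0$.

(ii) The cochain $k_t$ is alternating because $e_t$ is. By (i) it thus suffices to treat $\x=(0,1,\infty)$, for which \eqref{eq:kernel} reads
\[
k_t(0,1,\infty)=\frac{\log|t|}{t-1}-\frac{\log|1-t|}{t}.
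\]
On $(0,1)$ this is a sum of two positive functions, each with integral $\sum_{m\ge1}m^{-2}=\pi^2/6$. The element $t\mapsto1/(1-t)$ of $G$ cyclically permutes the points $0,1,\infty$ and the three intervals between them. By (i), the kernel is therefore positive with integral $\pi^2/3$ on each of these intervals.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Ott} and Theorem \ref{thm:formula}}

Let $c$ be as in Theorem \ref{thm:formula}, and write $c_t=c(t,\,\cdot\,)$, a cochain of degree $n-3\ge0$. Then \eqref{eq:primitive} says that $p=\pi^{-2}\int_\R k_t\cup c_t\,dt$. All identities below hold almost everywhere, and Fubini's theorem allows us to integrate them over $t$.

By Lemma \ref{lem:kernel}\,(ii) the integral converges absolutely and $\|p\|_\infty\le\|c\|_\infty$. By Lemma \ref{lem:kernel}\,(i) and the invariance of $c$, the substitution $t\mapsto gt$ shows that $p$ is $G$-invariant. The equation $\delta c=0$, evaluated with $t$ as first argument, says that $\delta c_t=c$. Since $\delta k_t=\delta\delta e_t=0$, the Leibniz rule and Lemma \ref{lem:kernel}\,(ii) give
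\[
\delta p=\frac1{\pi^2}\int_\R k_t\cup c\,dt=\Or\cup c.
\]
This proves Theorem \ref{thm:formula}. By Section \ref{sec:cohomology}, every strongly reducible class of degree $n>2$ has a representative of the form $\Or\cup c$, and Theorem \ref{thm:Ott} follows. \qed

\section{Vanishing in large degree}\label{sec:aligned}

Let $X$ be the upper half-plane with its hyperbolic metric $d$. Fix a point $o\in X$ and a torsion-free uniform lattice $\Gamma<G$, which acts freely on $X$. We will construct a bounded primitive on the tuples that lie close to a geodesic, after showing that these tuples suffice.

\subsection{Aligned chains}

For $k\ge-1$ let $C_k$ be the real vector space with basis $X^{k+1}$, equipped with the $\ell^1$-norm and the usual boundary $\partial$. In particular, $C_{-1}=\R$ is spanned by the empty tuple. Cochains are extended linearly to chains. An operator is called bounded if it is bounded in each degree, and chain maps are required to be the identity in degree $-1$.

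The cone $x*(x_0,\dots,x_k)=(x,x_0,\dots,x_k)$ satisfies $\partial(x*z)=z-x*\partial z$. Suppose we are given a chain map $f\colon C_\bullet\to C_\bullet$ and a point $m(\tau)\in X$ for each non-empty tuple $\tau$. Put $h=0$ on $C_{-1}$ and
\begin{equation}\label{eq:cone}
h\tau=m(\tau)*(\tau-f\tau-h\partial\tau).
\end{equation}
By induction the chain in parentheses is a cycle, and $\partial h+h\partial=\Id-f$. The homotopy $h$ is bounded if $f$ is, and it is $\Gamma$-equivariant if $f$ and $m$ are.

An \emph{axis} of a tuple is a complete geodesic at distance at most $1$ from each of its vertices. A tuple is \emph{aligned} if it has an axis. The aligned tuples span a subcomplex $A_\bullet\subset C_\bullet$. Since the $1$-neighborhood of a geodesic is convex, every tuple in the convex hull of an aligned tuple is again aligned.

\begin{proposition}\label{prop:aligned}
There is a bounded $\Gamma$-equivariant chain map $\varphi\colon C_\bullet\to A_\bullet$.
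\end{proposition}

\begin{proof}
Let $a(\tau)$ be the point of the convex hull of $\tau$ nearest to $o$. The recursion $S\tau=a(\tau)*S\partial\tau$ defines a bounded chain map $S$. Applying \eqref{eq:cone} to $S$ and $a$, we get a bounded $U$ with $\partial U+U\partial=\Id-S$. All vertices of $U\tau$ lie in the convex hull of $\tau$, so $U$ preserves $A_\bullet$.

We claim that $o*S\tau\in A_\bullet$. Each tuple in $S\tau$ has the form $(a(\tau_k),\dots,a(\tau_0))$ for a flag of faces $\tau=\tau_k\supset\dots\supset\tau_0=(x)$. Let $\ell$ be a complete geodesic through $o$ and $x$, and suppose that $a(\tau_j)$ is at distance $\rho>0$ from $\ell$. By the nearest point property, the angle at $a(\tau_j)$ between $o$ and $x$ is at least $\pi/2$. But all of $\ell$ is seen from $a(\tau_j)$ under the angle $2\arcsin(1/\cosh\rho)$. Hence $\cosh\rho\le\sqrt2$ and $\rho<1$, which proves the claim.

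Every cycle $z\in A_k$ is thus the boundary of the chain $Uz+o*Sz\in A_{k+1}$, whose norm is at most a constant times $\|z\|$. We now define $\varphi$ by induction on the degree. On one tuple $\tau$ from each $\Gamma$-orbit, let $\varphi\tau$ be this filling of the cycle $\varphi\partial\tau$. Since $\Gamma$ acts freely, we may extend equivariantly.
\end{proof}

\subsection{A chain homotopy}\label{subsec:homotopy}

Choose a smooth $\Gamma$-equivariant partition of unity $(\lambda_v)_{v\in\Gamma o}$ on $X$, with $\lambda_v$ supported within a fixed distance $r$ of $v$. Let $\Delta(\tau)$ be the geodesic simplex spanned by $\tau$, parametrized by radial projection of the affine simplex in the hyperboloid model. As in the classical proofs of de Rham's theorem, put
\[
\Phi\tau=\sum_{v_0,\dots,v_k}\Bigl(\int_{\Delta(\tau)}\lambda_{v_0}\,d\lambda_{v_1}\wedge\dots\wedge d\lambda_{v_k}\Bigr)\,(v_0,\dots,v_k)\qquad(\tau\in X^{k+1}).
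\]
The identities $\sum\lambda_v=1$ and $\sum d\lambda_v=0$, together with Stokes' theorem, show that $\Phi$ is a $\Gamma$-equivariant chain map. It vanishes in degrees $k\ge3$ because $\dim X=2$. It is bounded in degree $0$, and also in degree $2$ because triangles have area at most $\pi$. In degree $1$ it is an integral with respect to arc length,
\begin{equation}\label{eq:edge}
\Phi(x,y)=\int_{[x,y]}\phi_z\,|dz|,
\end{equation}
where $\phi_z$ is a $1$-chain of uniformly bounded norm with vertices within distance $r$ of $z$.

For $\tau=(x_0,\dots,x_k)$ let $m(\tau)$ be the midpoint of $[x_i,x_j]$, where $(i,j)$ is the lexicographically first pair maximizing $d(x_i,x_j)$. From now on, $h$ denotes the homotopy \eqref{eq:cone} for $\Phi$ and this $m$. It is $\Gamma$-equivariant and satisfies
\begin{equation}\label{eq:homotopy}
\partial h+h\partial=\Id-\Phi.
\end{equation}

\subsection{Primitives attached to geodesics}

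Fix $n>2$ and a bounded $G$-invariant cocycle $c\colon X^{n+1}\to\R$ that is $L$-Lipschitz in each variable. Below, $C$ denotes constants that depend only on $c$ and the partition of unity.

\begin{lemma}\label{lem:infinity}
There are cochains $b_\xi\colon X^n\to\R$, indexed by $\xi\in B$, which are bounded by $\|c\|_\infty$, are $L$-Lipschitz in each variable, and satisfy $\delta b_\xi=c$ and $b_{g\xi}(g\sigma)=b_\xi(\sigma)$ for all $g\in G$ and $\sigma\in X^n$.
\end{lemma}

\begin{proof}
The primitives of $c$ obeying these two bounds form a $G$-invariant convex set that is compact for pointwise convergence. It contains $c(o,\,\cdot\,)$. The stabilizer of $0\in B$ is solvable, so by repeated use of the Markov--Kakutani theorem it fixes some element $b_0$ of this set. Put $b_{g0}(\sigma)=b_0(g^{-1}\sigma)$.
\end{proof}

For a complete geodesic $\ell$ with endpoints $\xi,\eta$, put $b_\ell=\frac12(b_\xi+b_\eta)$. Although $h$ need not be bounded, we have the following estimate.

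\begin{proposition}\label{prop:estimate}
If $\ell$ and $\ell'$ are axes of the same tuple $\tau\in X^{n-1}$, then
\[
|(b_\ell-b_{\ell'})(h\tau)|\le C.
\]
\end{proposition}

\begin{proof}
Choose the coordinate on $X$ so that $\ell$ is the imaginary axis, and put $s(z)=\log|z|$. This is the position of the foot of $z$ on $\ell$. Thus $s$ is $1$-Lipschitz and weakly monotone along every geodesic, and $|s(z)-s(z')|\ge d(z,z')-2$ on the $1$-neighborhood of $\ell$. Let $s_-$ and $s_+$ be the least and greatest values of $s$ on the vertices of $\tau$, and put
\[
w(z)=e^{s_--s(z)}+e^{s(z)-s_+}.
\]

\step1 For $y_1,\dots,y_n$ within distance $r+1$ of $\ell$, we claim that
\begin{equation}\label{eq:decay}
|(b_\ell-b_{\ell'})(y_1,\dots,y_n)|\le C\sum_{j=1}^n w(y_j).
\end{equation}

Let $\xi,\eta$ be the endpoints of $\ell'$, with $|\xi|\le|\eta|\le\infty$. Then $|\xi|\le|z|\le|\eta|$ on $\ell'$. As $\ell'$ is an axis of $\tau$, it follows that $|\xi|\le e^{s_-+1}$ and $|\eta|\ge e^{s_+-1}$. Equivariance under the translation $z\mapsto z+\xi$ gives $b_\xi(y_1,\dots,y_n)=b_0(y_1-\xi,\dots,y_n-\xi)$, while
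\[
d(y_j,y_j-\xi)\le\frac{|\xi|}{\operatorname{Im}y_j}=\frac{|\xi|}{|y_j|}\cosh d(y_j,\ell)\le Ce^{s_--s(y_j)}.
\]
The Lipschitz property now bounds $|b_\xi-b_0|$ at $(y_1,\dots,y_n)$ by $C\sum e^{s_--s(y_j)}$. After applying $z\mapsto-1/z$, the same argument bounds $|b_\eta-b_\infty|$ by $C\sum e^{s(y_j)-s_+}$. This proves \eqref{eq:decay}.

\step2 If $z$ lies on the segment between two vertices $x,y$ of $\tau$, then
\begin{equation}\label{eq:weight}
w(z)\le e^2\bigl(e^{-d(x,z)}+e^{-d(z,y)}\bigr).
\end{equation}

Indeed, we may assume $s(x)\le s(z)\le s(y)$. Then $s(z)-s_-\ge d(x,z)-2$ and $s_+-s(z)\ge d(z,y)-2$.

\step3 Unwinding \eqref{eq:cone} expresses $h\tau$ as a signed sum of the chains
\[
m(\tau_{n-2})*\dots*m(\tau_j)*(\tau_j-\Phi\tau_j),
\]
one for each flag of faces $\tau=\tau_{n-2}\supset\dots\supset\tau_j$, where $j\ge0$ and $\tau_i$ has degree $i$. The number of flags depends only on $n$. Since $b_\ell-b_{\ell'}$ is bounded, and $\Phi$ is bounded outside degree $1$, it remains to consider the chains
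\[
m(\tau_{n-2})*\dots*m(\tau_1)*\Phi(x,y),\qquad\tau_1=(x,y).
\]
Put $T=d(x,y)$. Each $m(\tau_i)$ here is the midpoint of a segment of length at least $T$ between vertices of $\tau$, so $w(m(\tau_i))\le Ce^{-T/2}$ by \eqref{eq:weight}. Each vertex $v$ of the chain $\phi_z$ in \eqref{eq:edge} satisfies $w(v)\le e^rw(z)$. All these points lie within distance $r+1$ of $\ell$. By \eqref{eq:decay} and \eqref{eq:weight}, the value of $b_\ell-b_{\ell'}$ on such a chain is therefore at most
\[
C\int_0^T\bigl(e^{-T/2}+e^{-t}+e^{t-T}\bigr)\,dt\le C\bigl(Te^{-T/2}+2\bigr)
\]
in absolute value. This is bounded independently of $T$.
\end{proof}

\begin{proposition}\label{prop:primitive}
There is a bounded $\Gamma$-invariant linear form $q$ on $A_{n-1}$ such that $q\circ\partial=c$ on $A_n$.
\end{proposition}

\begin{proof}
Choose $\Gamma$-equivariantly an axis $\ell(\tau)$ for every aligned $\tau\in X^{n-1}$. Define $\Gamma$-invariant linear forms on $A_{n-2}$ and $A_{n-1}$ by
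\[
F(\tau)=b_{\ell(\tau)}(h\tau),\qquad q(\sigma)=c(h\sigma)+F(\partial\sigma).
\]
Since $c$ is a cocycle and $\Phi=0$ in degree $n$, \eqref{eq:homotopy} gives $q\circ\partial=c\circ h\partial=c$.

Now let $\sigma\in X^n$ have an axis $\ell$. This is also an axis of each face $\sigma_i$, obtained by omitting the $i$-th vertex. From $c(h\sigma)=b_\ell(\partial h\sigma)$ and \eqref{eq:homotopy} we obtain
\[
q(\sigma)=b_\ell(\sigma-\Phi\sigma)+\sum_{i=0}^{n-1}(-1)^i\bigl(b_{\ell(\sigma_i)}-b_\ell\bigr)(h\sigma_i).
\]
The first term is bounded because $\Phi$ is bounded in degree $n-1\ge2$. The sum is bounded by Proposition \ref{prop:estimate}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:all}}

We use two further standard facts. First, the isomorphism \eqref{eq:model} is induced by the Poisson transform, which extends a boundary cochain harmonically to $X$ in each variable and evaluates it at $(g_0o,\dots,g_no)$ \cite[Sec.~7.5]{Monod}. Second, the restriction map $H^n_{\cb}(G;\R)\to H^n_{\mathrm b}(\Gamma;\R)$ to a lattice is injective \cite[Prop.~2.4.1]{BM02}.

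Let $\alpha\in H^n_{\cb}(G;\R)$ with $n>2$. By the first fact, $\alpha$ is represented by a bounded $G$-invariant cocycle $c$ on $X^{n+1}$ that is harmonic in each variable. By Harnack's inequality, $c$ is uniformly Lipschitz in each variable for the hyperbolic metric. Take $\varphi$ and $q$ from Propositions \ref{prop:aligned} and \ref{prop:primitive}. Applying \eqref{eq:cone} to $\varphi$ and the midpoints $m$, we get a bounded $\Gamma$-equivariant $H$ with $\partial H+H\partial=\Id-\varphi$. Therefore
\[
c=c\circ\varphi+c\circ H\partial=\delta\,(q\circ\varphi+c\circ H).
\]
The cochain in parentheses is bounded and $\Gamma$-invariant. Restricting it to the orbit $\Gamma o$ shows that $\alpha$ vanishes in $H^n_{\mathrm b}(\Gamma;\R)$. By the second fact, $\alpha=0$. \qed

\end{document}
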